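\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\trace}{trace}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\title[Four dimensional biharmonic hypersurfaces]{A short proof that four dimensional biharmonic hypersurfaces in nonzero space forms have constant mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Guan, Li and Vrancken that the mean curvature of a four dimensional biharmonic hypersurface in a nonzero space form is constant. Polynomial elimination is replaced by a comparison of leading terms of Puiseux series, and every computation is done by hand. A brief additional argument extends the result to hypersurfaces of spheres in all higher dimensions.
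\end{abstract}

\maketitle

\section{Introduction}

A map $\phi$ between Riemannian manifolds is biharmonic if it is a critical point of the bienergy
\[
E_2(\phi)=\frac12\int|\tau(\phi)|^2\,d\mu,
\]
where $\tau(\phi)$ denotes the tension field. The Euler--Lagrange equation was derived by Jiang \cite{J}. A submanifold is biharmonic if its isometric immersion is. For submanifolds of spheres, Balmu\c{s}, Montaldo and Oniciuc \cite{BMO1} made the following conjecture.

\begin{conjecture}
The mean curvature of a biharmonic submanifold of a sphere is constant.
\end{conjecture}

For hypersurfaces of dimension $n=2,3,4,5$, this was established in \cite{CMO1}, \cite{BMO2}, \cite{GLV} and \cite{FHZ2}, respectively. Our purpose is to give a simple proof of the result of Guan, Li and Vrancken. We write $\mathbb{R}^{n+1}(c)$ for the space form of curvature $c$, and all hypersurfaces are connected.

\begin{theorem}[\cite{GLV}]\label{main}
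If $c\neq0$, then every biharmonic hypersurface $M^4$ of $\mathbb{R}^5(c)$ has constant mean curvature.
\end{theorem}

The proof in \cite{GLV} builds on the method of Fu, Hong and Zhan \cite{FHZ1}. It quotes Fu's theorem \cite{F} for the case of at most three principal curvatures, and shows by elimination that the principal curvatures are constant on the level sets of the mean curvature $H$. Further eliminations then lead to polynomials of degrees $428$ and $118$.

We start from the same differential equations along a gradient line of $H$ (see \cite{FH,KU}), but we need nothing else from the geometry. We express their solution rationally in three functions $z,t,u$. If $z$ and $t$ are algebraically dependent, we expand the solution at a pole of $H$. If they are independent, we expand it at $t=0$. In both cases the leading terms are inconsistent. The sign of $c$ plays no role, and neither does the number of distinct principal curvatures. The tools are classical: the linearization of Riccati equations, and the balancing of leading terms familiar from the Kovalevskaya--Painlev\'e test.

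For $c\le0$, Chen's conjecture and its generalization predict that biharmonic submanifolds are minimal. For hypersurfaces of any dimension this was recently proved by Wang \cite{W} and by Fu, Hong and Yang \cite{FHY}; the latter paper also credits a proof for $c=0$ to Abraham. The arguments in \cite{W,FHY} continue the same differential equations in real time and rely on the sign of $\trace A^2-nc$, where $A$ is the Weingarten operator. In the sphere they bound a nonconstant $H$ without excluding it, and \cite{FHY} lists the spherical problem in general dimension as open. Since our proof hardly uses the dimension, it also yields the following result.

\begin{theorem}\label{sphere}
For every $n\ge4$, every biharmonic hypersurface of $\mathbb{S}^{n+1}$ has constant mean curvature.
\end{theorem}

Section 2 contains the differential equations and our conventions on Puiseux series. In Section 3 we prove three lemmas, valid in every dimension. Theorem \ref{main} is proved in Section 4. Section 5, which is not needed for Theorem \ref{main}, supplies the additional step for Theorem \ref{sphere}.

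\section{Preliminaries}

Let $M^n$ be a hypersurface of $\mathbb{R}^{n+1}(c)$, with Weingarten operator $A$ and mean curvature $H=\frac1n\trace A$ relative to a local unit normal. Put $\Delta=-\operatorname{div}\grad$. We use the standard form of the biharmonic equation (see \cite{J,CMO2,FH}).

\begin{proposition}
$M^n$ is biharmonic exactly when
\begin{equation}\label{bih}
\Delta H+H\trace A^2=ncH,\qquad 2A\grad H+nH\grad H=0.
\end{equation}
\end{proposition}

Throughout, the index $j$ runs from $2$ to $n$, and $i=\sqrt{-1}$. The next lemma is known \cite{FH,KU}. We include its proof, in the matrix form that is also used in \cite{W}.

\begin{lemma}\label{ode}
Suppose that $M^n$ is biharmonic and $\grad H\not\equiv0$. Then there are real analytic functions $\lambda,\lambda_j,\omega_j$ near $0\in\mathbb{R}$, with $\lambda$ nonconstant, such that
\begin{align}
\lambda_j'&=(\lambda_j-\lambda)\omega_j,\label{cod}\\
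\omega_j'&=\omega_j^2+\lambda\lambda_j+c,\label{ric}\\
\sum\lambda_j&=-3\lambda,\label{tr}\\
\lambda''&=T\lambda'+\lambda\Bigl(\lambda^2+\sum\lambda_j^2-nc\Bigr),\qquad T=\sum\omega_j.\label{nor}
\end{align}
\end{lemma}

\begin{proof}
Put $\lambda=-nH/2$, and work on an open set where $\grad\lambda\ne0$ and $A-\lambda$ has constant rank. By \eqref{bih}, the field $e=\grad\lambda/|\grad\lambda|$ satisfies $Ae=\lambda e$. The shape operator $BX=-\nabla_Xe$ of the level sets of $\lambda$ is symmetric on $e^\perp$. For $X\perp e$ the Codazzi equation gives
\[
(\nabla_eA)X=(\nabla_XA)e=(A-\lambda)BX.
\]
If a unit field $X\perp e$ satisfied $AX=\lambda X$, the inner product with $X$ would give $e(\lambda)=0$. So $A-\lambda$ is invertible on $e^\perp$. The inner product with $e$ gives $\langle(A-\lambda)\nabla_ee,X\rangle=0$, whence $\nabla_ee=0$.

Take a parallel orthonormal frame of $e^\perp$ along an integral curve of $e$. The curvature tensor satisfies $R(X,e)e=(B'-B^2)X$, so the Codazzi and Gauss equations read
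\[
A'=(A-\lambda)B,\qquad B'=B^2+\lambda A+c\qquad\text{on }e^\perp.
\]
As $A'$ is symmetric, $A$ and $B$ commute. Choose the frame so that both are diagonal at the initial point. They remain diagonal, by uniqueness for this system with $\lambda$ given. Their entries $\lambda_j,\omega_j$ satisfy \eqref{cod} and \eqref{ric}. Equation \eqref{tr} says that $\trace A=-2\lambda$, and \eqref{nor} follows from \eqref{bih} because $\Delta\lambda=-\lambda''+T\lambda'$. Finally, \eqref{cod}--\eqref{tr} form a polynomial autonomous system, so the solution is analytic.
\end{proof}

The only other result we need is the theorem of Newton and Puiseux \cite[Chapter IV, \S3]{Wa}.

\begin{theorem}\label{pui}
If $\mathbb{F}$ is an algebraically closed field of characteristic zero, then the field $\bigcup_{N\ge1}\mathbb{F}((t^{1/N}))$ of formal Puiseux series is algebraically closed.
\end{theorem}

Let $\ord f$ be the smallest exponent in a series $f$, with $\ord0=\infty$. We write $f=O(g)$ if $\ord f\ge\ord g$, $f=o(g)$ if $\ord f>\ord g$, and $f\sim g$ if $f-g=o(g)$. No convergence is involved.

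We apply Theorem \ref{pui} to a field $K$ of meromorphic germs at $0$ that is closed under differentiation, in two situations.
\begin{itemize}
\item[(a)] $K$ is algebraic over $\C(t)$, where $t\in K$ is nonconstant. Take $\mathbb{F}=\C$.
\item[(b)] $K$ is algebraic over $\C(z,t)$, where $z,t\in K$ are algebraically independent over $\C$. Take for $\mathbb{F}$ the algebraic closure of $\C(z)$.
\end{itemize}
In either situation $K$ embeds in the field of Puiseux series in $t$ over $\mathbb{F}$. Differentiation becomes $t'\partial_t$ in (a) and $z'\partial_z+t'\partial_t$ in (b), since in characteristic zero a derivation extends uniquely to an algebraic extension. We use these formulas to define $f'$ for every series $f$.

\section{Biharmonic hypersurfaces in $\mathbb{R}^{n+1}(c)$}

In this section $c\ne0$, and $\lambda,\lambda_j,\omega_j$ are as in Lemma \ref{ode}. We first rewrite \eqref{nor} in two ways. The second one also appears in \cite[Section 2]{FHY}.

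\begin{lemma}
With $\sigma$ arbitrary, we have
\begin{gather}
2\lambda''-(T+6\sigma)\lambda'+\bigl(\lambda^2-c+(n+2)\sigma^2\bigr)\lambda+\sum(\lambda_j-\lambda)(\omega_j-\sigma)^2=0,\label{key}\\
\sum(\lambda_j-\lambda)\omega_j\Bigl(\omega_j-\frac T3\Bigr)+\lambda\Bigl(3\lambda^2+2\sum\lambda_j^2-(2n+1)c\Bigr)=0.\label{cubic}
\end{gather}
\end{lemma}

\begin{proof}
Equation \eqref{tr} and its first derivative give
\begin{equation}\label{mom}
\sum(\lambda_j-\lambda)=-(n+2)\lambda,\qquad \sum(\lambda_j-\lambda)\omega_j=-3\lambda'.
\end{equation}
Hence the left side of \eqref{key} does not depend on $\sigma$. One more differentiation gives
\[
2\sum(\lambda_j-\lambda)\omega_j^2-T\lambda'+\lambda\Bigl(3\lambda^2+\sum\lambda_j^2-(n+2)c\Bigr)=-3\lambda''.
\]
Removing $\lambda\sum\lambda_j^2$ by \eqref{nor}, we get \eqref{key} with $\sigma=0$. Removing instead $\lambda''$ by \eqref{nor} and $\lambda'$ by \eqref{mom}, we get \eqref{cubic}.
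\end{proof}

\begin{lemma}\label{pole}
The functions $\lambda_j,\omega_j$ are not all algebraic over $\C(\lambda)$.
\end{lemma}

\begin{proof}
Suppose they are. The field that they generate over $\C$ is closed under differentiation, so by (a) we may expand them in $t=1/\lambda$. Put $\eta=t'/t$ and $\delta=-\ord\eta$. Every series $f\neq0$ satisfies
\[
f'=(\ord f+o(1))\,\eta f.
\]

\emph{Step 1: all $\lambda_j,\omega_j$ are $O(\eta)$.} Let $-d$ be the least of their orders. By \eqref{tr}, $d\ge1$. Suppose that $d>\delta$, and let $a_j,b_j,\ell$ be the coefficients of $t^{-d}$ in $\omega_j,\lambda_j,\lambda$. The derivatives $\lambda_j',\omega_j'$ are $o(t^{-2d})$, so \eqref{cod}--\eqref{tr} give
\[
(b_j-\ell)a_j=0,\qquad a_j^2+\ell b_j=0,\qquad \sum b_j=-3\ell.
\]
If $\ell\ne0$, the first two equations force $b_j\in\{0,\ell\}$, contradicting the third. Thus $\ell=0$, all $a_j$ vanish, and some $b_j$ does not. Whenever $b_j\ne0$, \eqref{cod} gives $\omega_j\sim-d\eta$, and then \eqref{ric} gives
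\[
\lambda\lambda_j\sim\omega_j'-\omega_j^2\sim d(\delta-d)\eta^2.
\]
So the nonzero $b_j$ are all equal, which contradicts $\sum b_j=0$. Hence $\delta\ge d\ge1$.

Integrating $1/(t\eta)$ term by term in $t$, we now obtain a series $s$ of order $\delta$ with $s'=1$. Divide all orders by $\delta$, so that
\[
\ord s=1,\qquad f'=(\ord f+o(1))f/s,\qquad \rho:=\ord\lambda\in[-1,0).
\]
From now on let $a_j,b_j,\ell$ be the constant terms of $-s\omega_j,\,s\lambda_j,\,s\lambda$, which are all $O(1)$. By \eqref{cod} and \eqref{ric},
\begin{equation}\label{bal}
(1-a_j)b_j=-\ell a_j,\qquad a_j(1-a_j)=\ell b_j.
\end{equation}

\emph{Step 2: $\ell=0$.} Otherwise \eqref{bal} and \eqref{tr} give $b_j^2=-a_j^2$ and $\sum a_j(1-a_j)=-3\ell^2$. The leading terms of \eqref{nor} then give
\[
2=\sum a_j+\ell^2+\sum b_j^2=-2\ell^2.
\]
Thus $\ell^2=-1$ and $\sum a_j(1-a_j)=3$. But squaring the second equation of \eqref{bal} gives $a_j^2(1-a_j)^2=a_j^2$. So $a_j\in\{0,2\}$ and $\sum a_j(1-a_j)\le0$, a contradiction.

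\emph{Step 3.} We now have $-1<\rho<0$, and $a_j\in\{0,1\}$ by \eqref{bal}. We evaluate \eqref{key} with $\sigma=-1/s$. Put $\varepsilon_j=\omega_j+1/s$.

If $a_j=0$, then $\lambda_j=o(\lambda)$, since otherwise $\lambda_j$ would have negative order while \eqref{cod} would give $\lambda_j'=o(\lambda_j/s)$. Hence $(\lambda_j-\lambda)\varepsilon_j^2\sim-\lambda/s^2$.

If $a_j=1$, then $\ord\varepsilon_j>-1$. Unless $\varepsilon_j=0$, equation \eqref{ric} gives
\[
(\ord\varepsilon_j+2+o(1))\,\varepsilon_j/s=\varepsilon_j'+2\varepsilon_j/s-\varepsilon_j^2=\lambda\lambda_j+c=O(\lambda/s).
\]
Hence $\varepsilon_j=O(\lambda)$, and $(\lambda_j-\lambda)\varepsilon_j^2=O(\lambda^2/s)=o(\lambda/s^2)$.

Let $N$ be the number of indices with $a_j=1$, so that $sT=-N+o(1)$. Dividing \eqref{key} by $\lambda/s^2$ and taking constant terms, we obtain
\begin{align*}
0&=2\rho(\rho-1)+(N+6)\rho+(n+2)-(n-1-N)\\
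&=2(\rho+1)^2+N(\rho+1)+1.
\end{align*}
This is impossible because $\rho>-1$.
\end{proof}

The last lemma linearizes \eqref{cod} and \eqref{ric}. Fix $k\in\C$ with $k^2=-c$.

\begin{lemma}\label{par}
There are complex valued analytic functions $z,t,u$ near $0$, with $t$ and $u$ nowhere zero, and nonzero constant symmetric $2\times2$ matrices $C_j$, such that
\begin{gather}
z'=\frac{kt}{2u},\qquad t'=\frac k2\Bigl(u+\frac1u\Bigr)t,\label{zt}\\
\omega_j+i\lambda_j=ku\,\frac{Q_j(z,z)}{Q_j(z,w)},\qquad
\omega_j-i\lambda_j=\frac ku\,\frac{Q_j(w,w)}{Q_j(z,w)},\label{rat}
\end{gather}
where $w=z-t$ and $Q_j(z,w)=(1,z)\,C_j\,(1,w)^{\top}$.
\end{lemma}

\begin{proof}
Equations \eqref{cod} and \eqref{ric} say that $E_j'=\omega_jE_j+LE_j+E_jL$, where
\[
E_j=\begin{pmatrix}\omega_j+i\lambda_j&k\\k&\omega_j-i\lambda_j\end{pmatrix},\qquad
L=-\frac12\begin{pmatrix}i\lambda&k\\k&-i\lambda\end{pmatrix}.
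\]
Choose an invertible solution of $G'=LG$ whose first column has nonzero entries at $0$, and write
\[
G=\begin{pmatrix}p&pz\\q&qw\end{pmatrix},\qquad u=p/q,\qquad t=z-w.
\]
Then $G'=LG$ gives $z'=kt/(2u)$ and $w'=-kut/2$, which proves \eqref{zt}. The derivative of $G^{-1}E_j(G^{-1})^\top$ is $\omega_j$ times itself. So $E_j$ is a scalar function times $GC_jG^\top$, with $C_j$ constant. Dividing the diagonal entries by the off-diagonal entry $k\neq0$ gives \eqref{rat}.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $n=4$ and $c\ne0$, and suppose that $\grad H\not\equiv0$. Take the functions of Lemmas \ref{ode} and \ref{par}. By \eqref{rat} and \eqref{tr}, the field $K=\C(z,t,u)$ contains $\lambda$ and all $\lambda_j,\omega_j$.

\medskip
\noindent\textbf{Case A.} \emph{$z$ and $t$ are algebraically dependent over $\C$.}
As $z'\neq0$, the function $t$ is algebraic over $\C(z)$. Differentiating its minimal equation shows that $t'/z'=1+u^2$ lies in $\C(z,t)$. Thus $K$ has transcendence degree one. Since $\lambda$ is nonconstant, $K$ is algebraic over $\C(\lambda)$, contrary to Lemma \ref{pole}.

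\medskip
\noindent\textbf{Case B.} \emph{$z$ and $t$ are algebraically independent over $\C$.}
Substituting \eqref{rat} into \eqref{cubic} gives a relation
\begin{equation}\label{rel}
\sum_{r=-3}^3f_r(z,t)\,u^r=0.
\end{equation}
The polynomials $Q_j(z,z)$ are nonzero, so the quotients of the $Q_j$ in \eqref{rat} are $1+O(t)$, and the rational functions $f_r$ are $O(1)$. Setting $t=0$ in \eqref{rel} amounts to replacing every $\lambda_j$ by $X$ and every $\omega_j$ by $Y$, where
\[
X=\frac k{2i}\Bigl(u-\frac1u\Bigr),\qquad Y=\frac k2\Bigl(u+\frac1u\Bigr),\qquad X^2+Y^2=-c.
\]
This turns $\lambda$ into $-X$ and the left side of \eqref{cubic} into $9X(c-X^2)$. Hence $f_3$ and $f_{-3}$ have order $0$.

It follows that $u$ is algebraic over $\C(z,t)$. By \eqref{zt}, $K$ is then closed under differentiation, and we expand its elements in $t$ as in (b). We have $\ord u=0$, since otherwise one of the two extreme terms of \eqref{rel} would have smaller order than all the others. Let $x,y\in\mathbb{F}$ be the coefficients of $t^0$ in $X,Y$. Then
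\[
\lambda_j=x+o(1),\qquad\omega_j=y+o(1),\qquad x^2+y^2=-c.
\]
By \eqref{zt}, $z'=O(t)$ and $t'=(y+o(1))t$. Therefore every series $f\ne0$ satisfies
\begin{equation}\label{rule}
f'=(y\ord f+o(1))f.
\end{equation}
In particular $\omega_j'=o(1)$, and \eqref{ric} gives $y^2-x^2+c=0$. So $x=0$, and $y=\pm k$ is a nonzero constant.

Now $\rho=\ord\lambda$ is positive, and \eqref{nor} and \eqref{rule} give $\rho^2=3\rho+4$. Thus $\rho=4$. With $\varepsilon_j=\omega_j-y$, equations \eqref{cod} and \eqref{ric} become
\[
\lambda_j'=(y+o(1))\lambda_j+O(t^4),\qquad \varepsilon_j'=(2y+o(1))\varepsilon_j+O(t^4).
\]
By \eqref{rule}, $\ord\lambda_j$ is either $1$ or at least $4$, and $\ord\varepsilon_j$ is either $2$ or at least $4$. Hence
\begin{equation}\label{small}
\lambda_j=O(t),\qquad\varepsilon_j=O(t^2).
\end{equation}
Finally, take $\sigma=y$ in \eqref{key}. The sum $\sum(\lambda_j-\lambda)\varepsilon_j^2$ is $O(t^5)$. The remaining terms add up to
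\[
\bigl(2\cdot16-9\cdot4+7+o(1)\bigr)y^2\lambda\sim3y^2\lambda,
\]
which has order $4$. This contradiction proves Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{sphere}}

Let $c=1$, $n\ge4$ and $m=n-1$, and argue as in Section 4. Case A is unchanged. In Case B, setting $t=0$ turns the left side of \eqref{cubic} into
\[
\frac m9X\bigl(m(m+6)-(6m+9)X^2\bigr),
\]
which is again cubic in $X$. So $\ord u=0$ and \eqref{rule} holds. Equation \eqref{ric} gives $y^2-mx^2/3+1=0$, so again $x=0$ and $y^2=-1$. Equation \eqref{nor} gives $\rho^2=m\rho+n$, so $\rho=n$, and \eqref{small} follows as before.

Write $\lambda_j=b_jt+o(t)$ and $\varepsilon_j=a_jt^2+o(t^2)$. By \eqref{mom}, both $\sum\lambda_j$ and $\sum\lambda_j\varepsilon_j$ are $O(t^n)$. Hence
\begin{equation}\label{ab}
\sum b_j=0,\qquad\sum a_jb_j=0.
\end{equation}
We compute $a_j$ and $b_j$ from \eqref{rat}. With a dot denoting $d/dz$, put
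\[
P_j=Q_j(z,z),\qquad D_j=\dot P_j^2-2P_j\ddot P_j=-4\det C_j,\qquad
\beta_j=\frac{\dot P_j}{P_j}-\frac1m\sum_{l=2}^n\frac{\dot P_l}{P_l}.
\]
Since $Q_j(z,w)=P_j-t\dot P_j/2$ and $ku=y+o(1)$, the first equation of \eqref{rat} gives $2i(b_j-b_l)=y(\beta_j-\beta_l)$. By \eqref{ab}, $2ib_j=y\beta_j$. The product of the two equations of \eqref{rat} gives
\begin{equation}\label{det}
\omega_j^2+\lambda_j^2+1=\frac{D_jt^2}{4Q_j(z,w)^2},
\end{equation}
so that $2ya_j+b_j^2=D_j/(4P_j^2)$. The second equation of \eqref{ab} therefore becomes the following identity in $\C(z)$:
\begin{equation}\label{last}
\sum\beta_j\Bigl(\beta_j^2-\frac{D_j}{P_j^2}\Bigr)=0.
\end{equation}

The original functions $\lambda_j,\omega_j$ are real, so \eqref{det} shows that $D_j\ne0$. Thus every root $z_0$ of $P_j$ is simple, and $D_j/P_j^2$ has leading term $(z-z_0)^{-2}$ there. Suppose that $z_0$ is a root of exactly $\theta m$ of the $m$ polynomials $P_j$. The coefficient of $(z-z_0)^{-3}$ in \eqref{last} is
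\[
\theta m(1-\theta)\bigl((1-\theta)^2-1\bigr)-(1-\theta)m\theta^3=-2m\theta^2(1-\theta),
\]
so $\theta\in\{0,1\}$. Hence the $P_j$ have the same roots, and the $C_j$ are proportional. By \eqref{rat} the $\lambda_j$ are all equal, so $\lambda_j=-3\lambda/m$. Now \eqref{cod} and \eqref{rule} give $\rho=1+m/3$, whereas $\rho=n=1+m$. This contradiction proves Theorem \ref{sphere}. \qed

\begin{thebibliography}{BMO2}

\bibitem[BMO1]{BMO1} A. Balmu\c{s}, S. Montaldo and C. Oniciuc, \emph{Classification results for biharmonic submanifolds in spheres}, Israel J. Math. 168 (2008), 201--220.

\bibitem[BMO2]{BMO2} A. Balmu\c{s}, S. Montaldo and C. Oniciuc, \emph{Biharmonic hypersurfaces in 4-dimensional space forms}, Math. Nachr. 283 (2010), 1696--1705.

\bibitem[CMO1]{CMO1} R. Caddeo, S. Montaldo and C. Oniciuc, \emph{Biharmonic submanifolds of $\mathbb{S}^3$}, Internat. J. Math. 12 (2001), 867--876.

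\bibitem[CMO2]{CMO2} R. Caddeo, S. Montaldo and C. Oniciuc, \emph{Biharmonic submanifolds in spheres}, Israel J. Math. 130 (2002), 109--123.

\bibitem[F]{F} Y. Fu, \emph{Biharmonic hypersurfaces with three distinct principal curvatures in spheres}, Math. Nachr. 288 (2015), 763--774.

\bibitem[FH]{FH} Y. Fu and M.-C. Hong, \emph{Biharmonic hypersurfaces with constant scalar curvature in space forms}, Pacific J. Math. 294 (2018), 329--350.

\bibitem[FHY]{FHY} Y. Fu, M.-C. Hong and D. Yang, \emph{Biharmonic hypersurfaces in space forms}, arXiv:2610.04165.

\bibitem[FHZ1]{FHZ1} Y. Fu, M.-C. Hong and X. Zhan, \emph{On Chen's biharmonic conjecture for hypersurfaces in $\mathbb{R}^5$}, Adv. Math. 383 (2021), 107697.

\bibitem[FHZ2]{FHZ2} Y. Fu, M.-C. Hong and X. Zhan, \emph{Biharmonic conjectures on hypersurfaces in a space form}, Trans. Amer. Math. Soc. 376 (2023), 8411--8445.

\bibitem[GLV]{GLV} Z. Guan, H. Li and L. Vrancken, \emph{Four dimensional biharmonic hypersurfaces in nonzero space form have constant mean curvature}, J. Geom. Phys. 160 (2021), 103984; arXiv:2007.13589.

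\bibitem[J]{J} G. Y. Jiang, \emph{2-harmonic maps and their first and second variational formulas}, Chinese Ann. Math. Ser. A 7 (1986), 389--402.

\bibitem[KU]{KU} N. Koiso and H. Urakawa, \emph{Biharmonic submanifolds in a Riemannian manifold}, Osaka J. Math. 55 (2018), 325--346.

\bibitem[Wa]{Wa} R. J. Walker, \emph{Algebraic Curves}, Princeton University Press, 1950.

\bibitem[W]{W} Z. Wang, \emph{Minimality and nonlinear spectral rigidity of hypersurfaces in real space forms}, arXiv:2610.00214.

\end{thebibliography}

\end{document}
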